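\documentclass[reqno,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\Lie}{\mathrm L}
\newcommand{\ve}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\la}{\lambda}
\newcommand{\pp}{\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Ancient Ricci flows from orbifold cylinders}
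\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct complete noncollapsed ancient Ricci flows whose blow-down at time $-\infty$ is a shrinking cylinder with isolated orbifold singularities. This proves a conjecture of Deruelle and Ozuch. In dimension four, quotients of both $S^3\times\R$ and $S^2\times\R^2$ occur. For $S^3\times\R$ the bubbles force the radius of the neck at a rate that is not integrable in time, and the end of the flow opens {\it logarithmically}. In every even dimension $n\ge6$ the same method gives ancient flows from spherical orbifolds, and immortal flows converging to hyperbolic orbifolds, with Calabi bubbles. This was a second conjecture of these authors.
\end{abstract}
\maketitle

\section{Introduction}

{\bf Ancient Ricci flows and their blow-downs.} Singularities of the Ricci flow
$$\pp_tg=-2\Ric(g)$$
are modeled on noncollapsed ancient solutions \cite{Per}. In dimension three these are classified \cite{Bre,BDS}, and their blow-downs at time $-\infty$ are smooth. In dimension four, the structure theory of Bamler \cite{Bam} allows the blow-down to be a shrinking soliton with isolated orbifold singularities. It is a basic question which orbifolds occur. The cylinders are of particular interest, since they describe necks.

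{\bf The Calabi metrics.} Let $n=2m\ge4$, let $\Z_m$ act on $\C^m$ by scalars, and write $\delta$ for the flat metric, $J$ for the complex structure and $r=|x|$. Blowing up the origin of $\C^m/\Z_m$ gives the line bundle $\cO(-m)$ over $\mathbb{CP}^{m-1}$. Set
$$u=(r^n+\ve^n)^{2/n},\qquad \ve>0.$$
The Calabi metric $g_\ve$ on $\cO(-m)$ equals $(r^2/u)^{m-1}\delta$ on the span of $x$ and $Jx$, and $(u/r^2)\delta$ on its orthogonal complement \cite{Cal}. For $m=2$ it is the Eguchi-Hanson metric \cite{EH}. It is complete, K\"ahler and Ricci-flat, and $g_\ve=\delta+O(\ve^nr^{-n})$ at infinity. One checks directly that
\begin{equation}\label{u}
\nabla u=2x,\qquad \Delta u=2n,\qquad |\nabla u|^2=4u-4\ve^nu^{1-m}.
\end{equation}
Hence the generator of scaling is
\begin{equation}\label{Z}
Z_\ve:=\tfrac12\ve\pp_\ve g_\ve=g_\ve-\tfrac12\Lie_xg_\ve=g_\ve-\tfrac12\nabla^2u,
\end{equation}
where $\Lie$ is the Lie derivative. This tensor is $J$-invariant, trace-free and divergence-free, and $\|Z_\ve\|_{L^2}^2=\ve^n\|Z_1\|^2_{L^2}>0$.

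{\bf The orbifold solitons.} We consider gradient solitons $(O,g_o,f)$, normalized by $\Ric+\nabla^2f=\frac\la2g_o$, of three kinds. To each we attach a number $\ell$.
\begin{itemize}
\item[(N)] {\it The neck.} Here $n=4$ and $O=(S^3\times\R)/\Z_2$, where $S^3\times\R\subset\R\times\R^3\times\R$ and $\Z_2$ acts by $-1$ on the last four coordinates. We have $\la=1$ and $\ell=\frac12$.
\item[(C)] {\it The other cylinders, and the spheres.} Here $O=(S^{2d}\times\R^{n-2d})/\Z_m$ with $1\le d\le m$ and $(d,m)\ne(2,2)$. We view $S^{2d}\times\R^{n-2d}\subset\R\times\C^d\times\C^{m-d}$, and $\Z_m$ acts by scalars on $\C^m$. We have $\la=1$ and $\ell=\frac{d(d-1)}{(2d-1)(m-1)}$.
\item[(H)] {\it Hyperbolic orbifolds.} Here $m\ge3$, and $O$ is any closed hyperbolic orbifold whose singularities are all isolated and of type $\C^m/\Z_m$. We have $\la=-1$ and $\ell=-\frac n{2(n-1)}$.
\end{itemize}
In cases (N) and (C) there are two singular points, both of type $\C^m/\Z_m$. In all cases, $M$ denotes the smooth manifold obtained by blowing up the singular points $p_j$.

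{\bf Bubbling along the Ricci flow.} Brendle and Kapouleas \cite{BK} built a collapsed ancient flow by gluing Eguchi-Hanson metrics into a flat orbifold. Appleton \cite{App} found Eguchi-Hanson blow-up limits at finite time singularities. Deruelle and Ozuch \cite{DO} constructed, in dimension four, ancient flows coming from spherical orbifolds and immortal flows converging to certain compact Einstein orbifolds, with arbitrary hyperk\"ahler bubbles. In \cite[Section 1.4]{DO} they made the following conjectures, among others.
\begin{itemize}
\item[(I)] There are ancient Ricci flows coming from orbifold cylinders.
\item[(II)] In each dimension $2m\ge6$, there are ancient flows coming from $S^{2m}/\Z_m$, and immortal flows converging to hyperbolic orbifolds with $\C^m/\Z_m$ singularities, along which Calabi metrics bubble off.
\end{itemize}
To our knowledge both have remained open.

{\bf Results: ancient and immortal flows with orbifold limits.} Our main theorem proves (I) and the ancient part of (II).

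\begin{theorem}\label{thm1}
In cases {\rm(N)} and {\rm(C)} there is a complete Ricci flow $(M,g(t))$, $t\le-T$, which is $\kappa$-noncollapsed on all scales and has the following properties as $t\to-\infty$.
\begin{enumerate}
\item Up to diffeomorphisms, $|t|^{-1}g(t)$ converges to $g_o$, smoothly on compact subsets of the regular part of $O$ and in the pointed Gromov-Hausdorff sense.
\item Based at a point of either exceptional divisor, $|t|^{-\ell}g(t)$ converges smoothly in the pointed sense to the Calabi metric $g_1$. Moreover
$$\sup_M|\Rm|\sim|t|^{-\ell},\qquad\sup_M|\Ric|\lesssim|t|^{-1}.$$
\item In case {\rm(N)} there is $c>0$ such that, in suitable coordinates on the end, $g(t)$ is $(1+O(|t|^{-1}))$-bi-Lipschitz to
\begin{equation}\label{end}
dz^2+\big(4|t|+c\log(|t|+z^2)\big)g_{S^3}\qquad\text{on }\{z\ge\sqrt{|t|}\},
\end{equation}
where $g_{S^3}$ is the unit round metric.
\end{enumerate}
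\end{theorem}

The second theorem gives the immortal part of (II) for every orbifold of the stated kind.

\begin{theorem}\label{thm2}
In case {\rm(H)} there is a Ricci flow $(M,g(t))$, $t\ge T$, such that $t^{-1}g(t)$ converges to $g_o$ as $t\to\infty$ in the sense of Theorem \ref{thm1}(1). Based at a point of any exceptional divisor, $t^{-\frac n{2(n-1)}}g(t)$ converges to a Calabi metric.
\end{theorem}

\begin{remark}\rm
\begin{enumerate}
\item In case (N) we choose the complex structures at the two singular points to be mirror images. Then $M$ is the double of the disc bundle of $\cO(-2)$ with a point removed, that is, $S^2\times S^2$ minus a point.
\item The list contains every $S^j\times\R^{n-j}$, $j\ge2$, that has a quotient with a singularity $\C^m/\Z_m$, except for $S^4$, which is treated in \cite{DO}. Indeed, for odd $j$ the local group has a real eigenvalue, which forces $n=4$ and $j=3$.
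\item Appendix \ref{appB} shows that orbifolds as in (H) exist when $m$ is prime. We do not address their existence for other $m$. Nor do we treat the conjectures of \cite{DO} on the Bryant soliton, on uniqueness, or on general Ricci-flat bubbles.
\end{enumerate}
\end{remark}

This work is motivated by the paper of Sire, Wei, Zheng and Zhou \cite{SWZZ} on the Yang-Mills heat flow, and by its predecessor \cite{GNT}. In \cite{SWZZ} the scale of an instanton is read off from an orthogonality condition, in which only the value of the outer solution at the center matters. A logarithmic tail in the data makes this forcing just fail to be integrable, and so determines the long-time dynamics. We use the first part of this idea. The orthogonality condition gives the scaling law
\begin{equation}\label{law}
\frac d{dt}\log\sigma=-\frac{\Scal-\Scal^*}{n-2}\,(p_j,t)
\end{equation}
for a bubble $\sigma(t)g_1$. Here $\Scal^*=\sum\Rm(e_i,e_k,Je_k,Je_i)$ is the $*$-scalar curvature of the orbifold flow, with the sign for which $\Scal^*=\Scal$ on K\"ahler manifolds. For $n=4$ this law is contained in \cite{DO}, and its right side is the obstruction of Biquard \cite{Biq} and Morteza and Viaclovsky \cite{MV}; see also \cite{Ozu}.

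On the neck, a borderline forcing resembling that of \cite{SWZZ} appears, with the roles reversed. By \eqref{law}, the bubbles have volume of order $|t|^{-1}$ relative to the neck. This is exactly the growth rate of the mode that changes the radius of the neck, so the bubbles force the squared radius at the rate $dt/|t|$. No bounded perturbation of the cylinder absorbs this forcing, but the logarithmic tail in \eqref{end} does. Its sign is decisive, because for $c<0$ the metric \eqref{end} would pinch at every time. We prove $c>0$ with Perelman's variation formulas. This resonance and its resolution are the main new points. The linear estimate follows the blow-up method of \cite{BK,DO}.

Section \ref{s2} sets up the gluing scheme and states the linear estimate. Section \ref{s3} derives the scaling law and the approximate solutions in cases (C) and (H). Section \ref{s4} solves the outer problem on the neck. Section \ref{s5} controls the scaling parameters, and Section \ref{s6} completes the proofs.

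\section{The gluing scheme and the linear estimate}\label{s2}

We work with the rescaled flow
\begin{equation}\label{RF}
\pp_sg=-2\Ric(g)+\la g+\Lie_Yg,\qquad t=-\la e^{-\la s},
\end{equation}
where $Y$ is any complete time-dependent vector field. If $g$ solves \eqref{RF}, then the pull-back of $|t|g$ by the flow of $-Y$ is a Ricci flow. We write $\Delta_Lh=\Delta h+2\Rm(h)-\Ric\circ h-h\circ\Ric$, where $\Rm(h,h)=K((\tr h)^2-|h|^2)$ in constant curvature $K$. In cases (N) and (C) the spherical factor has $\Ric=\frac12g_o$, so
\begin{equation}\label{half}
\Rm_{g_o}(h,h)\le\tfrac12|h|^2,
\end{equation}
with equality only for multiples of the metric of that factor.

Fix a small $r_0$ and a chart $x\in\C^m/\Z_m$, $r<4r_0$, at each $p_j$. We take normal coordinates in cases (C) and (H), and the conformal coordinates of Section \ref{s4} in case (N). If $m=2$, the rotation of the first complex coordinate is an isometric circle action on $O$ which lifts to $M$. {\it In that case all tensors below are taken to be invariant under this action.}

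Let $\chi$ be smooth, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Put $\chi_\ve=\chi(r/\ve)$ and $\eta=1-\chi(r/r_0)$. The bubble at $p_j$ has size
$$\ve_j=\ve e^{\xi_j},\qquad\text{where}\quad\ve=e^{as},\quad a=\frac{\la-\ell}2,$$
and $\xi_j$ is small. In cases (N) and (C) we have $a>0$ and $s$ is very negative. In case (H) we have $a=-\frac{n-2}{4(n-1)}$ and $s\ge s_0$ is large. So $\ve$ is always small.

Let $\vr=(r^n+\ve_j^n)^{1/n}$ for $r\le2r_0$, extended smoothly and positively so that $\vr=1$ outside the balls $\{r\le3r_0\}$. We write $T=O(\omega)$ if $|\nabla^iT|\le C_i\omega\vr^{-i}$ for all $i\ge0$. On $O$ we use $r$ in place of $\vr$. Thus $Z_{\ve_j}=O(\ve^n\vr^{-n})$. The projection onto the scaling direction at $p_j$ is
$$\pi_j(h)=\|Z_{\ve_j}\|_{L^2}^{-2}\int\eta\,\langle h,Z_{\ve_j}\rangle_{g_{\ve_j}}dV_{g_{\ve_j}}.$$
For every $\mu>0$,
\begin{equation}\label{pi}
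|h|\le\vr^{-\mu}\quad\Longrightarrow\quad|\pi_j(h)|\lesssim\ve^{-\mu}.
\end{equation}

Perturbations are measured by the weight $w=\ve^\beta\vr^{-\theta}$. We set $\gamma=\beta-\theta$ and choose
$$
\begin{array}{c|ccc}
 &\beta&\theta&\nu\\ \hline
\text{(N)}&9/2&1&3/2\\
\text{(C)}&2+\theta&\text{just below }n-2&1\\
\text{(H)}&15/8&1/8&1
\end{array}
$$
In case (C) we have $an=m(1-\ell)>1$. Indeed $an=2$ if $m=2$, and $an\ge\frac{m(m-1)}{2m-1}$ if $m\ge3$. So we can arrange that
\begin{equation}\label{par}
0<\theta<n-2,\qquad\gamma-2\le\nu<\min\{\gamma,2\gamma-2\},\qquad a\beta>1\ \text{ if }\la=1.
\end{equation}
Finally, let $\bar\ve=\ve(s)$ if $\la=1$, and $\bar\ve=\ve(s_0)$ if $\la=-1$.

\begin{definition}\label{def}
An approximate solution is a smooth family of complete metrics $G$ and vector fields $X$ on $M$, depending on $s$ and on the $\ve_j$, such that the following hold for small $\ve$ and $|\xi|\le\bar\ve^{\,\nu/2}$.
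\begin{itemize}
\item[(A1)] On $\{r\le2r_0\}$ near $p_j$,
$$G=g_{\ve_j}+O(\vr^2),\qquad X=O(\vr),\qquad\ve_j\pp_{\ve_j}G=2\eta Z_{\ve_j}+O(\ve^n\vr^{2-n}).$$
Elsewhere $G$ does not depend on $\ve_j$.
\item[(A2)] As $\ve\to0$, $(G,X)$ converges smoothly to $(g_o,-\nabla f)$ on compact subsets of the regular part. Outside the balls $\{r\le r_0\}$, the metric $G$ has uniformly bounded geometry and $\nabla X=O(1)$. If $\la=1$, then $\Rm_G(h,h)\le(\frac12+o(1))|h|^2$ there, uniformly.
\item[(A3)] The error
$$E:=\pp_sG+a\sum_j\ve_j\pp_{\ve_j}G+2\Ric(G)-\la G-\Lie_XG$$
satisfies $E=O(w\vr^{-2})$ and $|\pi_j(E)|\lesssim\ve^\nu$.
\end{itemize}
\end{definition}

Given an approximate solution, we seek $g=G+h$ solving \eqref{RF} with $Y=X+W$, where $W^k=g^{il}(\Gamma(g)_{il}^k-\Gamma(G)_{il}^k)$ is the DeTurck field. With $b_j=\xi_j'$, this equation reads
\begin{equation}\label{heq}
\pp_sh=\cL h+Q(h)-E-\sum_jb_j\,\ve_j\pp_{\ve_j}G,\qquad\cL h:=\Delta_{L,G}h+\la h+\Lie_Xh,
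\end{equation}
where $Q(h)=(g^{il}-G^{il})\nabla_i\nabla_lh+\nabla h*\nabla h+\Rm*h*h$. Rather than impose $\pi_j(h)=0$ exactly, we let the scales respond to this projection:
\begin{equation}\label{xieq}
\xi_j'=b_j=\ve_j^{-2}\pi_j(h).
\end{equation}

We need the following known facts about the Calabi metric.

\begin{lemma}[\cite{DWW,DK,Biq,MV}]\label{ker}
On $(\cO(-m),g_1)$ one has $-\Delta_L\ge0$ on $L^2$. Suppose $\Delta_Lh=0$ and $h=O(r^{-\theta})$ for some $\theta>0$. If $m\ge3$, then $h\in\R Z_1$. If $m=2$, then $h$ lies in the span of $Z_1$ and of the real and imaginary parts of a tensor that transforms under $U(2)$ like $dz_1\wedge dz_2$.
\end{lemma}

In particular, for $m=2$ the circle-invariant solutions are again the multiples of $Z_1$. The linear estimate is as follows.

\begin{lemma}\label{lin}
There are $\ve_*>0$ and $C$ with the following property. Suppose $\ve\le\ve_*$, $|\xi|\le\bar\ve^{\,\nu/2}$ and $|\xi'|\le1$ on $[s_0,s_1]$. If $h$ is a bounded solution of $\pp_sh=\cL h+F$ with $h(s_0)=0$, then
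$$\sup\frac{|h|}w\le C\Big(\sup\frac{\vr^2|F|}w+\sup_{j,s}\ve^{-\gamma}|\pi_j(h)|\Big).$$
\end{lemma}

The proof is given in Appendix \ref{appA}.

\section{The scaling law}\label{s3}

We first compute the projection of the leading error. Here $g=g_1$, $Z=Z_1$, $\chi=\chi(r)$, and $\Ric'$ is the linearized Ricci tensor at $g$. Since $Z$ is trace-free and divergence-free and $\Delta_LZ=0$, integration by parts gives
\begin{equation}\label{orth}
\int\langle\Ric'(H),Z\rangle=0\ \text{ if }H=O(r^{2-n}),\qquad\int\langle\Lie_Yg,Z\rangle=0\ \text{ if }Y=O(r^{1-n}).
\end{equation}
Let $k$ be a $\Z_m$-invariant symmetric $2$-tensor on $\C^m$ whose coefficients are quadratic forms. Let $\Ric_0$, $\Scal_0$ and $\Scal^*_0$ be the curvatures of $\delta+k$ at the origin; they are linear in $k$. The tensor
$$\mathcal E(k)=2\Ric'(\chi k)-\Lie_{\chi\Ric_0x}\,g$$
is $O(r^{-n})$, because it vanishes when $g$ is replaced by $\delta$ and $\chi$ by $1$.

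\begin{proposition}\label{proj}
One has
$$\|Z\|_{L^2}^{-2}\int\langle\mathcal E(k),Z\rangle=\frac{\Scal_0-\Scal_0^*}{n-2}.$$
\end{proposition}

\begin{proof}
Both sides are linear in $k$ and invariant under $U(m)$. So we may average $k$ over $U(m)$. The invariant tensors form a space of dimension four, spanned by
$$\Lie_{r^2x}\delta,\qquad\Lie_{r^2Jx}\delta,\qquad r^2\delta,\qquad(\nabla^2r^4)^{1,1},$$
where the superscript denotes the $J$-invariant part. By \eqref{orth}, we may replace $\chi k$ by any $H$ with $H-\chi k=O(r^{2-n})$. We may also drop $\chi$ from the vector field, since $\Ric_0$ is now a multiple of the identity. Recall that $\Lie_xg=\nabla^2u$.

If $k=\Lie_Y\delta$, take $H=\Lie_{\chi Y}g$. Then $\Ric'(H)=0$ and $\Ric_0=0$, and both sides vanish.

If $k=r^2\delta$, take $H=ug$. Then $\Ric'(H)=-\frac{n-2}2\nabla^2u-ng$ and $\Ric_0=-(2n-2)\delta$. Hence
$$2\Ric'(H)-\Lie_{\Ric_0x}g=n\nabla^2u-2ng=-2nZ.$$
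The sectional curvature at the origin is $-2$, so $\Scal_0=-2n(n-1)$ and $\Scal_0^*=-2n$. Both sides equal $-2n$.

If $k=(\nabla^2r^4)^{1,1}$, take the K\"ahler variation $H=(\nabla^2u^2)^{1,1}$. Then $\Ric'(H)=-\frac12(\nabla^2\Delta u^2)^{1,1}$. By \eqref{u}, $\Delta u^2=(4n+8)u+\psi$ with $\psi=O(r^{2-n})$. Thus $\Ric_0=-(4n+8)\delta$, and
$$2\Ric'(H)-\Lie_{\Ric_0x}g=-(\nabla^2\psi)^{1,1}.$$
This is orthogonal to $Z$, by \eqref{orth} and the $J$-invariance of $Z$. The right side vanishes too, since $\delta+k$ is K\"ahler near the origin.
\end{proof}

A $J$-invariant factor of dimension $2d$ and constant curvature $K$ contributes $2d(2d-2)K$ to $\Scal-\Scal^*$. In case (C) we have $K=\frac1{2(2d-1)}$, and in case (H) we have $d=m$ and $K=-\frac1{2(n-1)}$. So in both cases $\ell=(\Scal-\Scal^*)/(n-2)$ at $p_j$, and $\sigma=|t|\ve^2$ solves \eqref{law}.

We will use the following elementary observation twice. On $\{r\ge2\ve\}$, each ansatz below is a smooth function of $x$ and of $\tau=\ve^n/r^n$. Suppose an expression built from it is $O(r^2)$ together with its $\tau$-derivatives, and vanishes at $\tau=0$. Then Taylor's formula shows that it equals
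\begin{equation}\label{taylor}
\ve^nT+O(\ve^{2n}r^{2-2n}),\qquad\text{with }T=O(r^{2-n})\text{ independent of }\ve.
\end{equation}

\begin{proposition}\label{appCH}
In cases {\rm(C)} and {\rm(H)} there is an approximate solution.
\end{proposition}

\begin{proof}
We work near $p_j$ and write $\ve$ for $\ve_j$. Set $X=-\chi_\ve\nabla f$ and
$$G=g_\ve+\chi_\ve(g_o-\delta)\ \text{ for }r\le r_0,\qquad G=g_o+\eta(g_\ve-\delta)\ \text{ for }r\ge2\ve.$$
Outside the balls $\{r\le2r_0\}$ this is $(g_o,-\nabla f)$. Conditions (A1) and (A2) follow from the definition and \eqref{half}.

We have $g_o=\delta+k+O(r^4)$ with $k$ quadratic, and $-\nabla f=(\Ric_0-\frac\la2)x+O(r^3)$. So on $\{r\le r_0\}$ we can write $E=E'+E''$, where $E''=O(\vr^2)$ and
$$E'=2aZ_\ve-\la\big(g_\ve-\tfrac12\Lie_{\chi_\ve x}g_\ve\big)+2\Ric'_{g_\ve}(\chi_\ve k)-\Lie_{\chi_\ve\Ric_0x}\,g_\ve=O(\ve^n\vr^{-n}).$$
Both $E$ and $E'$ vanish at $\tau=0$, so $E''=O(\ve^n\vr^{2-n})$ by \eqref{taylor}. On the annulus $r_0\le r\le2r_0$ we have $E=O(\ve^n)$. Since $\gamma\le2$ and $\theta<n-2$, it follows that $E=O(w\vr^{-2})$.

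The tensor $E'$ is a rescaling of a fixed tensor on $\cO(-m)$. By \eqref{Z}, \eqref{orth}, \eqref{pi} and Proposition \ref{proj},
$$\pi_j(E)=2a-\la+\ell+O(\ve^2)=O(\ve^2).$$
This proves (A3).
\end{proof}

\section{The outer problem on the neck}\label{s4}

In this section $n=4$, $a=\frac14$ and $\ve^4=e^s$. We write $g_o=g_S+dz^2$ and $f=z^2/4$, where $g_S$ is the round metric of radius $2$. The ansatz of Section \ref{s3} has an error of order $e^s$ in the outer region, whereas Lemma \ref{lin} needs $e^{a\beta s}$ with $a\beta>1$. We therefore have to find the term of order $e^s$ and remove it.

The cylinder is conformally flat. Near a singular point it has the chart
$$g_o=e^{2\varphi}\delta,\qquad e^{-\varphi}=|\mathbf n-x/4|\,|\mathbf n+x/4|,\qquad\mathbf n=(0,0,0,1),$$
in which $\Z_2$ acts by $x\mapsto-x$. We take $z_1=x_1+ix_2$ and $z_2=x_3+ix_4$. The chart at the other singular point is the mirror image. We have
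$$\varphi=-\frac{r^2}{16}+\frac{x_4^2}8+\varphi_4,\qquad f=\frac{x_4^2}4+f_4,\qquad\varphi_4,f_4=O(r^4).$$
The function $x_4^2$ has a natural extension to the Eguchi-Hanson space, namely
$$y=\frac u{2r^2}|z_2|^2-\frac12\operatorname{Re}z_2^2.$$
It is smooth on $\cO(-2)$, and $\Delta_{g_\ve}y=2$. Indeed $z_2^2$ is holomorphic, $\Delta u=8$, and $u(|z_1|^2-|z_2|^2)/r^2$ is harmonic, being a moment map for the action of $SU(2)$. With $\ve=\ve_j$, set
$$\varphi_\ve=-\frac u{16}+\frac y8+\chi_\ve\varphi_4,\qquad G_0=\eta\,e^{2\varphi_\ve}g_\ve+(1-\eta)g_o,\qquad f_0=\eta\Big(\frac y4+\chi_\ve f_4\Big)+(1-\eta)f.$$
Away from the singular points, $(G_0,f_0)=(g_o,f)$. With respect to $G_0$, define
$$S=\Ric+\nabla^2f_0-\tfrac12G_0,\qquad A=\tr S,\qquad B=\Scal+2\Delta f_0-|\nabla f_0|^2+f_0-\tfrac52.$$
These three quantities vanish on the cylinder. The error of the pair $(G_0,-\nabla f_0)$ is
$$E_0=\tfrac14\sum_j\ve_j\pp_{\ve_j}G_0+2S.$$

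\begin{lemma}\label{E0}
The quantities $E_0$, $A$ and $B$ are supported in the balls $\{r\le2r_0\}$ and are $O(\ve^4\vr^{-2})$. Near $p_j$,
$$S=-\tfrac14Z_{\ve_j}+O(\ve^4\vr^{-2}),\qquad E_0=\ve_j^4E_*+O(\ve^8r^{-6})\quad\text{for }r\ge2\ve_j.$$
Here $E_*=O(r^{-2})$ is a fixed compactly supported tensor on $O$.
\end{lemma}

\begin{proof}
We have $\Delta\varphi_\ve=-\frac14+O(\vr^2)$. The formula for the Ricci tensor of a conformal metric gives, on $\{r\le r_0\}$ and with derivatives taken in $g_\ve$,
$$2S=\nabla^2(2f_0-4\varphi_\ve)-(2\Delta\varphi_\ve+1)g_\ve+O(\vr^2)=\tfrac14\nabla^2u-\tfrac12g_\ve+O(\vr^2)=-\tfrac12Z_\ve+O(\vr^2).$$
Also $\frac14\ve\pp_\ve G_0=\frac12Z_\ve+O(\vr^2)$, and $\Delta f_0=\frac12+O(\vr^2)$. Since $Z_\ve$ is trace-free, the quantities $E_0$, $S+\frac14Z_\ve$, $A$ and $B$ are all $O(\vr^2)$. They vanish at $\tau=0$, so \eqref{taylor} applies.
\end{proof}

The next proposition fixes the sign of the resonant forcing.

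\begin{proposition}\label{sign}
One has $\displaystyle\int_O\langle E_*,g_S\rangle e^{-f}dV=\tfrac14\|Z_1\|_{L^2}^2>0$.
\end{proposition}

\begin{proof}
Take $\ve_1=\ve_2=e^{s/4}$. We drop the subscripts from $G_0$ and $f_0$, and a dot denotes $d/ds$. Thus $\dot G=E_0-2S$. Put
$$d\mu=e^{-f}dV,\qquad\psi=f-\tfrac12,\qquad q=\tfrac12\tr\dot G-\dot f.$$
Let $\Delta_f$ and $\dv_f$ be the Laplacian and the divergence for the measure $\mu$. The contracted Bianchi identity and the first variation of the scalar curvature give, as in \cite{Per},
\begin{gather*}
\dv_fS=\tfrac12dB,\qquad\Delta_f\psi=-\psi+B-A,\qquad(d\mu)^{\textstyle\cdot}=q\,d\mu,\\
\dot B=\dv_f\dv_f\dot G-\langle\dot G,S\rangle-q-2\Delta_fq.
\end{gather*}
Each of $A$, $B$, $q$ and $\dot f$ is compactly supported and $O(\ve^4\vr^{-2})$. So the integral of a product of two of them is $o(e^s)$. The same holds for $\int|E_0||S|\,d\mu$ and $\int|f||S|^2d\mu$, which are $O(\ve^6)$.

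Consider
$$\Phi=\int(A+B\psi)\,d\mu=\int\big(B(1+\psi)-\psi\big)\,d\mu.$$
The first expression shows that $\Phi=O(e^s)$. Differentiating the second gives
$$\dot\Phi=\int\big(\dot B(1+\psi)-\dot f-\psi q\big)\,d\mu+o(e^s).$$
Integration by parts gives
$$\int\dot B(1+\psi)\,d\mu=\int\big(\langle\dot G,\nabla^2f\rangle-(1+\psi)\langle\dot G,S\rangle-q+\psi q\big)\,d\mu+o(e^s).$$
Since $-\dot f=q-\frac12\tr\dot G$, all terms containing $q$ cancel, and
$$\dot\Phi=\int\big\langle\dot G,\ \nabla^2f-\tfrac12G-(1+\psi)S\big\rangle\,d\mu+o(e^s).$$
Now insert $\dot G=E_0-2S$. We have
$$-2\int\big\langle S,\nabla^2f-\tfrac12G\big\rangle\,d\mu=\int\big(\langle dB,d\psi\rangle+A\big)\,d\mu=\Phi+o(e^s),$$
and $2(1+\psi)=1+2f$. Therefore
$$\frac d{ds}\big(e^{-s}\Phi\big)=e^{-s}\int\big\langle E_0,\nabla^2f-\tfrac12G\big\rangle\,d\mu+e^{-s}\int|S|^2d\mu+o(1).$$
The tensor $\nabla^2f-\frac12G$ is bounded, and it tends to $-\frac12g_S$ away from the singular points. By Lemma \ref{E0} and dominated convergence, as $s\to-\infty$ the right side tends to
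$$-\tfrac12\int_O\langle E_*,g_S\rangle e^{-f}dV+\tfrac2{16}\|Z_1\|_{L^2}^2.$$
Since $e^{-s}\Phi$ is bounded, this limit is zero.
\end{proof}

We now solve the outer problem. On the cylinder, the operator $\cL$ becomes
$$\cL_o=L_S+\pp_z^2-\tfrac z2\pp_z,\qquad L_S=\Delta_{S^3}+2\Rm.$$
By \eqref{half}, the top eigenvalue of $L_S$ on $S^3$ is $1$, and its eigenspace is $\R g_S$. The rest of the spectrum lies below $1-2\alpha$ for some $\alpha\in(0,1)$. We write $\langle z\rangle=(1+z^2)^{1/2}$.

\begin{proposition}\label{outer}
The equation $\pp_sH=\cL_oH-e^sE_*$ has a solution on the regular part of $O$ of the form
$$H=e^s\big(H_1+H_2+(V(z)-c_*s)\,g_S\big),\qquad c_*>0.$$
Here $H_1=O(r^{-1/4})$ is compactly supported. The tensor $H_2$ and the function $V$ are smooth, and all three are independent of $s$. The tensor $H_2$, the function $V'$ and all their derivatives are bounded by multiples of $\langle z\rangle^{-\alpha}$. Finally, $V-c_*\log\langle z\rangle^2$ is bounded.
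\end{proposition}

\begin{proof}
On a small ball about a singular point, $\Delta r^{-1/4}\le-cr^{-9/4}$, and this dominates the lower order terms of $\cL_o$. By the maximum principle, the Dirichlet problem for $(1-\cL_o)H_1=-E_*$ on this ball has a solution $O(r^{-1/4})$. We cut it off inside the ball. Then $E_2:=E_*+(1-\cL_o)H_1$ is smooth and compactly supported. Since $\cL_og_S=g_S$, and $\cL_o$ is symmetric for the measure $e^{-f}dV$,
$$\int\langle E_2,g_S\rangle e^{-f}dV=\int\langle E_*,g_S\rangle e^{-f}dV>0.$$
Write $E_2=\phi(z)g_S+E_2^\perp$, with $E_2^\perp$ orthogonal to $g_S$ on each sphere. Then the mean $c_*$ of $\phi$ with respect to $e^{-z^2/4}dz$ is positive.

The semigroup of $\cL_o$ is the product of $e^{\tau L_S}$ and the Ornstein-Uhlenbeck semigroup $P_\tau$ in $z$. Mehler's formula gives
$$P_\tau\langle z\rangle^{-\alpha}\lesssim e^{\alpha\tau/2}\langle z\rangle^{-\alpha},\qquad\pp_zP_\tau=e^{-\tau/2}P_\tau\pp_z.$$
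On the orthogonal complement of $g_S$, the operator $e^{\tau L_S}$ has norm $O(e^{(1-2\alpha)\tau})$ on every Sobolev space of $S^3$. Hence
$$H_2=-\int_0^\infty e^{-\tau}e^{\tau\cL_o}E_2^\perp\,d\tau$$
converges, has the stated decay, and solves $(1-\cL_o)H_2=-E_2^\perp$.

It remains to solve $V''-\frac z2V'=\phi-c_*$. We take $V(0)=0$ and
$$V'(z)=e^{z^2/4}\int_z^\infty(c_*-\phi(\zeta))e^{-\zeta^2/4}d\zeta.$$
This function is odd, by the choice of $c_*$ and because $\phi$ is even. For large $z$ it equals
$$c_*\int_0^\infty e^{-z\zeta/2-\zeta^2/4}d\zeta=\frac{2c_*}z+O(z^{-3}),$$
which gives the bounds on $V$. All three pieces inherit the symmetries of $E_*$.
\end{proof}

\begin{proposition}\label{appN}
In case {\rm(N)} there is an approximate solution.
\end{proposition}

\begin{proof}
Let $Y_H=\dv H-\frac12\nabla\tr H$, computed with $g_o$. Then $-2\Ric'_{g_o}(H)+\Lie_{Y_H}g_o=\Delta_LH$. Set
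$$G=G_0+\chi_{\ve_j}H,\qquad X=-\nabla^{G_0}f_0+\chi_{\ve_j}Y_H,$$
where the cutoff equals $1$ away from the singular points. The terms of $E$ that are linear in $H$, computed on the cylinder, add up to $(\pp_s-\cL_o)H=-e^sE_*$.

Consider first the region $|z|\le1$, where $H=O(\ve^4|s|r^{-1/4})$. Condition (A1) follows from this bound. On $\{r\le2\ve_j\}$ we have $E=O(\ve^{7/4}|s|)$. Elsewhere, by Lemma \ref{E0},
$$E=(\ve_j^4-\ve^4)E_*+O(\ve^8|s|^2\vr^{-25/4}).$$
The last term contains the remainder in $E_0$, the products of $H$ with $G_0-g_o=O(\ve^4\vr^{-4})$, and the terms quadratic in $H$. Since $|\xi|\le\ve^{3/4}$ and $\vr\gtrsim\ve$, all these terms are $O(\ve^{9/2}\vr^{-3})=O(w\vr^{-2})$. By \eqref{pi}, $|\pi_j(E)|\lesssim\ve^{3/2}$.

In the region $|z|\ge1$ we have
\begin{equation}\label{U}
G=dz^2+Ug_S+e^sH_2,\qquad U=1+e^s(V-c_*s).
\end{equation}
Because $c_*>0$, we have $U\ge1$ for all $z$ when $s$ is very negative. Moreover $U'$ and its derivatives are $O(e^s)$. So $G$ has bounded geometry, and
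$$\Rm_G(h,h)\le\Big(\frac1{2U}+O(e^s)\Big)|h|^2.$$
This gives (A2).

The function $U$ is unbounded, so the nonlinear terms need a comment. For constant $U$, the Ricci tensor of $dz^2+Ug_S$ equals $\frac12g_S$. Hence each term of $E$ that is nonlinear in $H$ contains a factor $e^sV'$ or $e^sH_2$, or a derivative of one of them. It contains a second factor bounded by $Ce^s(|s|+\log\langle z\rangle)$, and its other factors are bounded since $U\ge1$. Thus $E$ and its derivatives are bounded by
$$Ce^{2s}(|s|+\log\langle z\rangle)\langle z\rangle^{-\alpha}\lesssim\ve^8|s|\lesssim w.$$
This proves (A3).
\end{proof}

\section{Solving for the scaling parameters}\label{s5}

From now on the three cases are treated together. Let $(h,\xi)$ solve \eqref{heq} and \eqref{xieq} on $[s_0,s_1]$, with $h(s_0)=0$ and $\xi(s_0)=0$. Let $K\ge1$, and assume that on this interval
\begin{equation}\label{boot}
|h|\le Kw,\qquad|\xi|\le\bar\ve^{\,\nu/2},\qquad|b|\le1.
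\end{equation}
We take $\ve\le\ve_*(K)$ small. Implicit constants do not depend on $K$, $s_0$ or $s_1$.

\begin{proposition}\label{scale}
Under these assumptions, $h=O(Kw)$ and
$$|b|\lesssim\ve^\nu,\qquad|\pi_j(h)|\lesssim\ve^\gamma,\qquad|\xi|\lesssim\bar\ve^{\,\nu}.$$
\end{proposition}

\begin{proof}
By \eqref{pi} and \eqref{xieq}, $|b|\lesssim K\ve^{\gamma-2}$. Since $\theta<n-2$,
\begin{equation}\label{bterm}
\ve_j\pp_{\ve_j}G=O(\ve^n\vr^{-n})=O(\ve^{2-\gamma}w\vr^{-2}).
\end{equation}
So the last two terms of \eqref{heq} are $O(Kw\vr^{-2})$.

Take a parabolic neighborhood whose size is a small multiple of $\vr$. Rescale it to unit size, and pull back by the flow of $X$. By (A1)--(A3), the background metric then has bounded geometry and bounded speed, and $w$ varies by a bounded factor. Also $|h|\lesssim K\ve^\gamma$ is small. The interior estimates for the Ricci-DeTurck equation \cite{Shi,Sim} bound all spatial derivatives of $h$, up to the initial time since $h(s_0)=0$. We may then regard \eqref{heq} as a linear equation for $h$ with controlled coefficients. Linear interior estimates give
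\begin{equation}\label{Q}
h=O(Kw),\qquad Q(h)=O(K^2w^2\vr^{-2}).
\end{equation}

We now differentiate $\pi_j(h)$ and estimate each term with \eqref{pi}.
\begin{itemize}
\item Differentiating the projection itself gives $O(K\ve^\gamma)$, since $|\ve_j'/\ve_j|\lesssim1$.
\item By (A1), $\cL h-\Delta_{L,g_{\ve_j}}h=O(Kw)$ on the support of $\eta$. Since $\Delta_LZ_{\ve_j}=0$, integration by parts leaves only terms with derivatives of $\eta$, which give $\pi_j(\Delta_{L,g_{\ve_j}}h)=O(K\ve^\beta)$. Hence $\pi_j(\cL h)=O(K\ve^\gamma)$.
\item By \eqref{Q}, $\pi_j(Q(h))=O(K^2\ve^{2\gamma-2})$.
\item By (A3) and (A1), $\pi_j(E)=O(\ve^\nu)$ and $\pi_j(\ve_j\pp_{\ve_j}G)=2+O(\ve^2)$.
\end{itemize}
In view of \eqref{par}, for $\ve\le\ve_*(K)$ we obtain
$$\frac d{ds}\pi_j(h)=-\big(2+O(\ve^2)\big)\ve_j^{-2}\pi_j(h)+O(\ve^\nu).$$
For a large constant $C$, the functions $\pm C\ve^{2+\nu}$ are barriers for this equation. Hence $|\pi_j(h)|\lesssim\ve^{2+\nu}\le\ve^\gamma$ and $|b|\lesssim\ve^\nu$. Integrating from $s_0$ gives the bound for $\xi$.
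\end{proof}

\section{Solving the nonlinear problem: Proof of Theorems \ref{thm1} and \ref{thm2}}\label{s6}

{\bf Closing the estimates.} Assume \eqref{boot}. Write \eqref{heq} as $\pp_sh=\cL h+F$. By (A3), \eqref{bterm}, \eqref{Q} and Proposition \ref{scale},
$$|F|\lesssim\big(1+K^2\ve^\gamma+\ve^{\nu+2-\gamma}\big)w\vr^{-2}\lesssim w\vr^{-2}.$$
Lemma \ref{lin} gives $|h|\le C_1w$, with $C_1$ independent of $K$. Fix $K=2C_1$, and then fix $\ve_*$ small. By Proposition \ref{scale}, each of the three bounds in \eqref{boot} then improves by a factor $\frac12$.

{\bf Existence.} The system \eqref{heq}, \eqref{xieq} can be solved for a short time from any state satisfying the improved bounds. To see this, prescribe a continuous $b$ with $|b|\le1$. After pulling back by the flow of $X$, equation \eqref{heq} is a Ricci-DeTurck equation with a moving background of bounded geometry. It has a unique bounded solution on an interval independent of $b$ \cite{Shi,Sim}. This solution depends continuously on $b$, and it is circle-invariant if $m=2$. The functions $\ve_j^{-2}\pi_j(h)$ are Lipschitz in $s$, uniformly in $b$, and start with modulus at most $\frac12$. On a shorter interval, Schauder's theorem therefore gives a fixed point of the map $b\mapsto(\ve_j^{-2}\pi_j(h))_j$.

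The length of this step is uniform on compact ranges of $s$. Hence a solution starting from zero at $s_0$ exists, and satisfies \eqref{boot}, as long as $\ve\le\ve_*$.

In case (H), take $s_0$ large. The solution exists on $[s_0,\infty)$, and $\xi$ converges because $|b|\lesssim\ve^\nu$.

In cases (N) and (C), fix $s_1$ with $\ve(s_1)\le\ve_*$ and let $s_0\to-\infty$. By Proposition \ref{scale} and the Arzel\`a-Ascoli theorem, a subsequence converges locally to a solution on $(-\infty,s_1]$ with
$$h=O(w),\qquad|\xi|\lesssim\ve^\nu.$$

In all cases $g=G+h$ is complete and solves \eqref{RF}. The field $X+W$ grows at most linearly, so it is complete, and we obtain a Ricci flow on $M$.

{\bf Asymptotics.} Since $w\lesssim\ve^\gamma$, condition (A2) gives the convergence to $g_o$ on the regular part. By (A1), the region $\{r\le\rho\}$ has diameter $O(\rho+\ve)$, which gives the Gromov-Hausdorff convergence.

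Also by (A1), $\ve_j^{-2}g$ converges to $g_1$ near the $j$-th divisor, and $\sup|\Rm(g)|\sim\ve^{-2}$. The factor $|t|\ve^2$ equals $|t|^\ell$ if $\la=1$, and $t^{-\ell}$ if $\la=-1$. This proves Theorem \ref{thm2}, and parts (1) and (2) of Theorem \ref{thm1} except for the Ricci bound.

For that bound, note that $\Ric(G)=O(1)$ by (A1) and (A2). Moreover $\Ric(g)-\Ric(G)=O(w\vr^{-2})=O(1)$, since $\gamma\ge2$ when $\la=1$.

Part (3), with $c=4c_*$, follows from \eqref{U}, Proposition \ref{outer} and $w\lesssim|t|^{-9/8}$, on replacing $z$ by $z/\sqrt{|t|}$.

{\bf Noncollapsing.} Put $U=1$ in case (C), and in the region $|z|\le1$ in case (N). The metric $g$ is uniformly bi-Lipschitz to $G$. So for each $\Lambda$, a ball $B(p,\rho)$ with $\rho\le\Lambda\sqrt{U(p)}$ has volume at least $\kappa(\Lambda)\rho^n$. It remains to find $\Lambda$ such that $|\Rm|\le\rho^{-2}$ on $B(p,\rho)$ forces $\rho\le\Lambda\sqrt{U(p)}$.

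Away from the singular points, $|\Rm(g)|$ is bounded below in case (C), and for $z$ in a bounded range in case (N). So a sequence of counterexamples with $\Lambda\to\infty$ can only occur in case (N), with $|z(p)|\to\infty$. After rescaling by $U(p)^{-1}$, a subsequence of these balls converges to a complete flat manifold that is bi-Lipschitz to $S^3\times\R$. This is impossible, since a simply connected complete flat $4$-manifold is $\R^4$. The proof of Theorem \ref{thm1} is complete. \qed

\appendix

\section{Proof of the linear estimate}\label{appA}

\begin{proof}[Proof of Lemma \ref{lin}]
Suppose the lemma fails. Then there is a sequence of solutions with $\sup\ve\to0$ and
$$\sup\frac{|h|}w=1,\qquad\sup\frac{\vr^2|F|}w\to0,\qquad\sup\ve^{-\gamma}|\pi_j(h)|\to0.$$
We extend $h$ and $F$ by zero for $s<s_0$.

We first show that $|h|/w\ge\frac12$ at some point $(x_*,s_*)$ with $x_*$ in a fixed compact set. This is only needed when $\la=1$. Let $\Omega$ be the complement of the balls $\{r\le3r_0\}$. On $\Omega$ we have $\pp_sG=-2\Ric+G+\Lie_XG+o(1)$. In the evolution of $|h|^2$, the terms with $\Ric$, $\la$ and $\nabla X$ therefore cancel. By (A2),
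\begin{equation}\label{kato}
\pp_s|h|\le\Delta|h|+X\cdot\nabla|h|+(1+o(1))|h|+|F|\qquad\text{on }\Omega.
\end{equation}
On $\Omega$ we have $w=e^{a\beta s}$ with $a\beta>1$, so $\frac34w$ is a supersolution. The maximum principle applies, since $h$ is bounded and $X$ grows at most linearly. If $|h|\le\frac34w$ held outside $\Omega$, it would thus hold everywhere, which is false. The claim follows.

Now rescale space by $\vr(x_*)$, rescale $s-s_*$ by $\vr(x_*)^2$, and divide $h$ by $w(x_*,s_*)$. By parabolic estimates, a subsequence converges locally uniformly to a nonzero solution $h$, defined for all rescaled times $\tau\le0$. There are three cases.

{\it Case 1: $\vr(x_*)/\ve$ stays bounded.} After a bounded change of scale, the limit solves $\pp_\tau h=\Delta_Lh$ on $(\cO(-m),g_1)$, with $|h|\le C\vr^{-\theta}$. By dominated convergence, $\int\langle h,Z_1\rangle=0$ at each time.

Interior estimates give $\pp_\tau^ih=O(\vr^{-\theta-2i})$. So for large $i$, the solution $\pp_\tau^ih$ is bounded in $L^2$, uniformly in $\tau$. Since $-\Delta_L\ge0$, the spectral theorem gives
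$$\|\pp_\tau^{i+1}h(\tau)\|_{L^2}\le(\tau-\tau')^{-1}\|\pp_\tau^ih(\tau')\|_{L^2}\to0\qquad\text{as }\tau'\to-\infty.$$
Thus $h$ is a bounded polynomial in $\tau$, so it is independent of $\tau$. By Lemma \ref{ker} it is a multiple of $Z_1$, and by orthogonality it is zero.

{\it Case 2: $\vr(x_*)/\ve\to\infty$ and $\vr(x_*)\to0$.} The limit lifts to a solution of the heat equation on $\R^n\setminus\{0\}$ with $|h|\le r^{-\theta}$. Since $\theta<n-2$, a cutoff argument shows that the equation holds across the origin. Then
$$|h(\tau)|\le e^{(\tau-\tau')\Delta}r^{-\theta}\to0\qquad\text{as }\tau'\to-\infty.$$

{\it Case 3: $\vr(x_*)$ stays bounded below.} Here we translate in time without rescaling. The limit solves
$$\pp_\tau h=\Delta_fh+2\Rm(h)$$
on the regular part of $O$. It is bounded by $Ce^{a\beta\tau}r^{-\theta}$ near the singular points, and by $Ce^{a\beta\tau}$ elsewhere. As in Case 2 the singularities are removable, and interior estimates give $|h|\le Ce^{a\beta\tau}$ on all of $O$.

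If $\la=1$, then \eqref{half} and the maximum principle give
$$\sup|h(\tau)|\le Ce^{\tau-\tau'}e^{a\beta\tau'}\to0\qquad\text{as }\tau'\to-\infty.$$

If $\la=-1$, the curvature is $K=-\frac1{2(n-1)}$. For trace-free $h$, the Bochner formula \cite{Koi} gives $\int|\nabla h|^2\ge n|K|\int|h|^2$, while $\Rm(h,h)=|K||h|^2$. For pure trace $h$ we have $2\Rm(h,h)=-|h|^2$. The operator preserves this splitting, so
$$-\Delta-2\Rm\ge(n-2)|K|=2|a|.$$
Since $\beta<2$,
$$\|h(\tau)\|_{L^2}\le Ce^{-2|a|(\tau-\tau')}e^{-|a|\beta\tau'}\to0\qquad\text{as }\tau'\to-\infty.$$

In every case the limit vanishes, which is a contradiction.
\end{proof}

\section{Hyperbolic orbifolds with Calabi singularities}\label{appB}

Let $m\ge3$ be prime, $\zeta=e^{2\pi i/m}$ and $c=\zeta+\bar\zeta$. Choose a totally real number field $\mathbb F\ne\mathbb Q$ containing $c$. Choose $\alpha\in\mathbb F$ positive, with all its other conjugates negative. The form
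$$\sum_{i=1}^m(x_i^2+c\,x_iy_i+y_i^2)-\alpha x_0^2$$
has signature $(2m,1)$, and its other conjugates are definite. So the integral points of the identity component of its orthogonal group form a cocompact lattice \cite{BHC}. This lattice contains the rotation $\rho$ that multiplies each $x_i+\zeta y_i$ by $\zeta$.

Elements of finite order have only finitely many characteristic polynomials. Choose a prime ideal modulo which these remain distinct. Let $\Lambda$ be the subgroup of elements congruent to a power of $\rho$ modulo this ideal. An element of finite order in $\Lambda$ then has the characteristic polynomial of a power of $\rho$. In particular, the kernel of the reduction map is torsion-free. So every nontrivial point stabilizer in $\Lambda$ has order $m$, and acts on the tangent space as $\Z_m$ acts on $\C^m$. Hence $\mathbb H^{2m}/\Lambda$ is an orbifold as in (H), with at least one singular point.

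\end{document}
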